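# Progressions of every length mix in finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $k$, the progression $x,xg,\dots,xg^{k-1}$ mixes in all large finite quasisimple groups. This answers a question of Gowers for these groups and proves the qualitative form of a conjecture of Tao. Previously the case $k=4$ was open even for $\mathrm{SL}_2(\mathbb F_p)$.

## 1. Introduction

For a finite group $G$ put
$$\mathrm{Mix}_k(G)=\sup\ \mathbb E_{g}\Big|\mathbb E_{x}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\mathbb Ef_i\Big|,$$
where the supremum is over functions $f_i:G\to\mathbb C$ with $|f_i|\le1$. Let $m(G)$ be the least degree of a nontrivial irreducible representation. Gowers [G1] proved mixing for $k=2$ when $m(G)$ is large, and asked about longer progressions. To my knowledge, the best previous results are the following.

- Tao [T] proved $\mathrm{Mix}_3(\mathrm{SL}_d(\mathbb F_q))\ll_d q^{-\min(d-1,2)/8}$ and conjectured an extension to all $k$.
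- For $k=3$, with the absolute value outside the average over $g$, Peluse [P] treated simple groups. Bhangale, Harsha and Roy [BHR] obtained the bound $O(m(G)^{-1/8})$ for all groups.
- For $k=4$, Tao [T] proved an $o(1)$ bound in $\mathrm{SL}_2(\mathbb F_q)$ with $g$ restricted to the elements diagonalisable over $\mathbb F_q$.

A group is *quasisimple* if it is perfect and is simple modulo its centre. Examples are the nonabelian simple groups and all but two of the groups $\mathrm{SL}_d(\mathbb F_q)$, $d\ge2$.

**Theorem 1.** *For every $k$, $\mathrm{Mix}_k(G)\to0$ as $|G|\to\infty$ through finite quasisimple groups.*

In particular, for sets $A_i\subseteq G$ of densities $\alpha_i$, there are $(\alpha_0\cdots\alpha_{k-1}+o(1))|G|^2$ pairs $(x,g)$ with $xg^i\in A_i$ for all $i$. The theorem is uniform in the rank. It does not give the power saving that Tao also conjectured, and it does not cover arbitrary groups with $m(G)$ large.

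Write $N=|G|$, $\mathbb Z_N=\mathbb Z/N\mathbb Z$, and $\mathcal C$ for complex conjugation. Define
$$\|f\|_s^{2^s}=\mathbb E_{x,g\in G}\ \mathbb E_{\mathbf n\in\mathbb Z_N^s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(xg^{\omega\cdot\mathbf n}).$$
This is an averaged Gowers norm of $f$ on cosets of cyclic subgroups.

**Theorem 2.** *For $s\ge1$ and $\delta>0$ there is $c>0$ such that, for every sufficiently large quasisimple $G$, if $|f|\le1$ and $\|f\|_s\ge\delta$, then $|\mathbb Ef|\ge c$.*

Both theorems follow from a rigidity statement.

**Theorem 3.** *For $s\ge2$ and $\delta>0$ there is $c>0$ with the following property. If $G$ is quasisimple and $\phi:G\to\mathbb R/\mathbb Z$ satisfies*
$$\mathbb P_{x,g,\mathbf n}\Big[\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}\phi(xg^{\omega\cdot\mathbf n})=0\Big]\ge\delta,$$
*then $\phi$ is constant on a set of density at least $c$.*

**Method.** We start from Solymosi's idea [So]: restrict a problem about a nonabelian group to cosets of an abelian subgroup, and apply the removal lemma there. One coset suffices to find a configuration. To count configurations we use the cosets of all cyclic subgroups. On these, removal (in the form of the multidimensional Szemerédi theorem) gives long progressions on which $\phi$ is exactly a polynomial. We glue these polynomials into a representation of an ultraproduct of the groups, and show that every element acts unipotently. Involutions then force the representation to be trivial.

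We also use the degree-lowering strategy of Peluse and Prendiville [PP], the $W$-trick and the estimate for products of dual functions from [GT], and commuting left and right actions on an ultraproduct as in [BT]. The gluing is in the spirit of the concatenation theorems of [TZ].

We write $g^x=x^{-1}gx$ and $[g,x]=g^{-1}g^x$. Random variables are uniform and independent unless stated otherwise.

## 2. Tools

**(Q) Quasirandomness** [G1, NP]. If $|f|\le1$, then
$$\mathbb E_a\big|\mathbb E_xf(x)\overline{f(ax)}\big|^2\le|\mathbb Ef|^4+1/m(G).$$
If $B\subseteq G$ has density greater than $m(G)^{-1/3}$, then $B^3=G$. For quasisimple $G$ with $|G|\to\infty$, we have $|G/Z(G)|\to\infty$, and so $m(G)\to\infty$ by Jordan's theorem.

**(LS) Larsen–Shalev** [LS, Theorem 1.1]. For fixed $a,b\ge1$, the law of $g^ah^b$ on a nonabelian finite simple group tends to the uniform law in total variation as the order tends to infinity.

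**(I) Malcolm** [Mal, Theorem 1]. Every element of a nonabelian finite simple group is a product of at most four involutions.

Both (LS) and (I) use the classification of finite simple groups.

**(Sz) Multidimensional Szemerédi theorem** [FK, G2]. For $M$ large in terms of $s,L,\eta$, every subset of $[M]^s$ of density at least $\eta$ contains a grid $\mathbf a+t\{0,\dots,L\}^s$ with $t\ge1$.

**(M) Manners** [Man, Theorem 1.3.3]. Let $d\ge1$, let $P$ be a large prime, let $X\subseteq\mathbb Z_P$, and let $v:X\to\mathbb R$. Suppose the alternating sum of $v$ vanishes on at least $\eta P^{d+2}$ cubes of dimension $d+1$ contained in $X$. Then $v$ agrees at $\gg_{d,\eta}P$ points with a nil-polynomial $n\mapsto F(p(n)\gamma_n)$. Here $\mathcal N/\Gamma$ is a filtered nilmanifold of degree $d$ and dimension $O_{d,\eta}(1)$, the maps $p:\mathbb Z\to\mathcal N$ and $F:\mathcal N\to\mathbb R$ are polynomial of degree at most $d$, and $\gamma_n\in\Gamma$.

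We need only the consequence that *these values of $v$ span a $\mathbb Q$-space of dimension $O_{d,\eta}(1)$*. Indeed, $F(p(n)\gamma)$ is a real polynomial of bounded degree in $n$ and the integer Mal'cev coordinates of $\gamma$. Its values lie in the $\mathbb Q$-span of its coefficients.

**Lemma 4.** *Fix $n\ne0$, and let $w=g^n$ or $w=[g^n,h]$. As $|G|\to\infty$ through quasisimple groups,*
$$\mathbb E f(y)f'(yw)=\mathbb Ef\,\mathbb Ef'+o(1)$$
*uniformly for $|f|,|f'|\le1$. Also $\mathbb P[g^n=1]\to0$.*

*Proof.* For a nontrivial irreducible character $\theta$ of $G/Z(G)$, (LS) gives
$$\big(\mathbb E\theta(g^n)/\theta(1)\big)^2=\mathbb E\theta(g^nh^n)/\theta(1)=o(1)$$
uniformly in $\theta$. If $\chi\ne1$ is an irreducible character of $G$, then $|\chi|^2$ is a character of $G/Z(G)$ containing the trivial character once. Hence
$$\epsilon_\chi:=\mathbb E|\chi(g^n)|^2/\chi(1)^2\le m(G)^{-2}+o(1)=o(1).$$
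Convolution with the law of $w$ has nontrivial eigenvalues $\mathbb E\chi(w)/\chi(1)$. Their moduli are at most $\epsilon_\chi^{1/2}$ in the first case and equal to $\epsilon_\chi$ in the second. Finally, $\mathbb P[g^n=1]\le\epsilon_\chi$. ∎

## 3. Reduction to Theorem 3

### Proof of Theorem 2

For each fixed $K$, Lemma 4 gives
$$\|f\|_1^2\le\mathbb E_{x,g}|\mathbb E_{n\in[K]}f(xg^n)|^2\le|\mathbb Ef|^2+1/K+o(1).$$
This proves the case $s=1$. Let $s\ge2$ and use induction. Implied constants depend on $s$ and $\delta$.

Define the dual function
$$D_g(x)=\mathbb E_{\mathbf n}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}f(xg^{\omega\cdot\mathbf n}),$$
and define $D'_h$ in the same way using the points $h^{\omega\cdot\mathbf n}x$. Since $h^nx=x(h^x)^n$, random left cubes and random right cubes have the same law. So $D:=\mathbb E_gD_g=\mathbb E_hD'_h$. As $\langle f,D\rangle=\|f\|_s^{2^s}$, we get
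$$\mathbb E_{g,h}\langle D'_h,D_g\rangle=\langle D,D\rangle\gg1.$$

For $g\in G$ and $\mathbf m\in\mathbb Z_N^{s-2}$, put
$$\Delta u(x)=\prod_{\omega\in\{0,1\}^{s-2}}\mathcal C^{|\omega|}u(xg^{\omega\cdot\mathbf m}),\qquad F=\Delta f.$$
Expand $F(xg^n)=\sum_\xi\hat F(x,\xi)e^{2\pi i\xi n}$ over $\xi\in\frac1N\mathbb Z/\mathbb Z$, and let
$$F^*(x)=\mathbb E_{i,j}F(xg^i)F(xg^j)\overline{F(xg^{i+j})}=\sum_\xi|\hat F(x,\xi)|^2\hat F(x,\xi).$$
The quantity $\langle D'_h,D_g\rangle$ is a Gowers inner product along $g$, with $D'_h$ at vertex $0$ and $f$ elsewhere. Cauchy–Schwarz in the first $s-2$ directions gives
$$|\langle D'_h,D_g\rangle|^{2^{s-2}}\le\mathbb E_{\mathbf m}|\langle\Delta D'_h,F^*\rangle|.$$

Left and right translations commute, so $\Delta D'_h$ is a product of left dual functions along $h$. Add a common uniform $\mathbf n$ to the averaging variable of each factor. This writes $\langle\Delta D'_h,F^*\rangle$ as an average of left Gowers inner products along $h$, with $F^*$ at one vertex and 1-bounded functions elsewhere. The Gowers–Cauchy–Schwarz and Hölder inequalities now give $\mathbb E_{g,\mathbf m}\|F^*\|_s\gg1$.

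Fix $g,\mathbf m$ with $\|F^*\|_s\gg1$. Write this norm using left cubes $x_\omega=h^{\omega\cdot\mathbf n}x$, replace $x$ by $xg^j$, and average over $j\in\mathbb Z_N$. We obtain
$$1\ll\mathbb E_{x,h,\mathbf n}\sum_{\sum(-1)^{|\omega|}\xi_\omega=0}\ \prod_\omega|\hat F(x_\omega,\xi_\omega)|^2.$$
Independently for each $x$, choose $\phi(x)=\xi$ with probability $|\hat F(x,\xi)|^2$. With the remaining probability choose $\phi(x)$ uniformly in $\mathbb R/\mathbb Z$.

By Lemma 4 the order of $h$ tends to infinity in probability, so the $x_\omega$ are distinct with probability $1-o(1)$. Thus, with probability $\gg1$, the function $\phi$ satisfies the hypothesis of Theorem 3 with a parameter $\gg1$. The expected proportion of pairs with $\phi(x)=\phi(x')$ is therefore $\gg1$. This says that
$$1\ll\sum_\xi\big(\mathbb E_x|\hat F(x,\xi)|^2\big)^2=\mathbb E_j\big|\mathbb E_xF(x)\overline{F(xg^j)}\big|^2.$$

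Put $f_a(x)=f(x)\overline{f(ax)}$. The average of the right side over $g,\mathbf m$ equals $\mathbb E_a\|f_a\|_{s-1}^{2^{s-1}}$. By induction $\mathbb E_a|\mathbb Ef_a|^2\gg1$, and (Q) gives $|\mathbb Ef|\gg1$. ∎

### Proof of Theorem 1

We may assume $k\ge3$. By telescoping and rescaling, it suffices to show that
$$\Theta:=\mathbb E_g\Big|\mathbb E_x\prod_if_i(xg^i)\Big|^2=o(1)$$
when some $f_j$ has mean zero.

Fix a large $w$ and put $W=\prod_{p\le w}p$. On $\mathbb Z_N$ define
$$\nu(n)=\prod_{p\mid N,\ p>w}\frac p{p-1}1_{p\nmid 1+Wn}.$$
This has mean $1$, and $g\mapsto g^{1+Wn}$ is a bijection of $G$ whenever $\nu(n)\ne0$. Hence
$$\Theta=\mathbb E_{a,x,g}\ \mathbb E_{m,n\in\mathbb Z_N}\nu(n)\prod_iF_i(m+iWn),\qquad F_i(m)=(f_i)_a(xg^{m+i}).$$

The vertices of a random $k$-cube in $\mathbb Z_N$ are pairwise independent. So the product of $\nu$ over any set of vertices has mean $\prod_{p\mid N,\,p>w}(1+O_k(p^{-2}))$. It follows that $\|\nu-1\|_{U^k}^{2^k}=O_k(1/w)$.

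Substitute $n\to n+\sum_in_i$ and $m\to m-W\sum_iin_i$. The factor $F_i$ does not involve $n_i$. Cauchy–Schwarz therefore shows that replacing $\nu$ by $1$ costs at most $\|\nu-1\|_{U^k}$.

After this replacement, make the same substitution using only the indices $i\ne j$. The $2^{k-1}$-th power of the modulus of the inner average is then at most the cube average of $F_j$ with differences in the subgroups $(j-i)W\mathbb Z_N$. These have index at most $kW$. Since $k-1\ge2$, positivity lets us enlarge them to $\mathbb Z_N$ one at a time. Thus
$$\Theta\le O_k(w^{-1/2^k})+O_{k,w}\big(\mathbb E_a\|(f_j)_a\|_{k-1}\big).$$
The last term is $o(1)$ by (Q) and Theorem 2. Let $w\to\infty$. ∎

The rest of the paper proves Theorem 3.

## 4. The ultraproduct

Suppose Theorem 3 fails for some $s=d+1\ge2$ and $\delta>0$. Take counterexamples whose largest level sets have density tending to zero. Lift the functions to $[0,1)$ and form an ultraproduct.

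From now on $G$, $Z$ and $\mathbb Z_N$ denote the ultraproducts of the groups, their centres and the cyclic groups. We have an internal function $\phi:G\to{}^*\mathbb R$. Probabilities refer to Loeb measure, for which Fubini's theorem holds (see [BT]). We write $\mu$ for the uniform measure on $G$. An *atom* of a function is a value taken with positive probability. Thus $\phi$ has no atoms. Densities of sets of integers are taken along the intervals $[1,M]$.

We have the following generation property.

**(G)** *If $\mu(X)>0$ and $b\ge1$, then $Z$ and $\{g^b:g\in X\}$ generate $G$.*

Indeed, we may take $X$ internal. By (LS), the set $\{g^bh^b:g,h\in X\}$ has positive measure in $G/Z$, and (Q) applies.

Call a random pair $(z,z')$ with uniform marginals *mixing* if $\mathbb P[z\in A,z'\in B]=\mu(A)\mu(B)$ for all measurable $A,B$. Independent pairs are mixing. By Lemma 4, so are $(y,yg^n)$ and $(y,y[g^n,h])$ for $n\neq0$.

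**Lemma 5.** *Let $(z,z')$ be mixing. Let $a,a'$ be internal maps $G\to{}^*\mathbb R$, or measurable maps to a standard Borel space. Almost surely, if $a(z)=a'(z')$, then this value is an atom of $a$.*

*Proof.* In the Borel case the two random variables are independent. In the internal case, discard the $J$ most frequent values of $a$. Group the other values into finitely many internal classes, each of probability at most $2/J$. The probability that $a(z)$ and $a'(z')$ lie in the same class is at most $2/J$. Discarded values that are not atoms contribute nothing. Let $J\to\infty$. ∎

### Lines and planes

A pair $(y,g)$ defines the *line* $(yg^n)_{n\in\mathbb Z}$. A triple $(y,g,h)$ defines the *plane* $y_{ij}=yh^jg^i$. Row $j$ is the line $(yh^j,g)$, and column $i$ is the line $(yg^i,h^{g^i})$. The two coordinate shifts are
$$S(y,g,h)=(yg,g,h^g),\qquad T(y,g,h)=(yh,g,h).$$

We always take $y$ uniform and independent of $(g,h)$. We call the following laws for $(g,h)$ *admissible*:

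- the uniform law on $G^2$, which is the default;
- for fixed $c\in G$ and $b\ge1$, the law of $(c^x,c^{xu^b})$ with $x,u$ uniform.

These laws are invariant under simultaneous conjugation, so $S$ and $T$ preserve measure.

For a countable $\mathbb Q$-space $\mathcal F$ of internal functions $G\to{}^*\mathbb R$, let $\mathcal F(X)$ be the $\mathbb Q$-span of their values on $X$. Call $\mathcal F$ *closed* for a law if, almost surely,
$$\mathcal F(y\langle g\rangle)\cap\mathcal F(y\langle h\rangle)=\mathcal F(y).$$

**Lemma 6.** *For each admissible law, every countable space is contained in a countable closed space. We may also require that every atom of every member belongs to the space as a constant function.*

*Proof.* Consider a finite sum $a(y,g)=\sum_n\psi_n(yg^n)$ with the $\psi_n$ in the current space. For each $j\ge1$, adjoin the internal function sending $y$ to the $j$-th most likely value of $a(y,g)$. Break ties by size, and use $0$ if there is no such value. Do this for all such sums, and adjoin all atoms of current members. Take the span, repeat countably many times, and take the union.

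The pair $(g,h)$ is obtained by applying one internal map to both entries of a mixing pair. So Lemma 5, applied for fixed $y$, shows that any common value $a(y,g)=a'(y,h)$ is almost surely the value at $y$ of an adjoined function. ∎

Fix such a space $\mathcal F$ for the uniform law, containing $\phi$ and $1$. Let $V_0$ be its space of constants, and put
$$V={}^*\mathbb R/V_0,\qquad\Lambda(X)=\mathcal F(X)/V_0.$$
Values of functions are henceforth taken in $V$. Almost surely $\phi(y)\ne0$, and
$$\Lambda(\text{row }j)\cap\Lambda(\text{column }i)=\Lambda(y_{ij})\quad\text{for all }i,j.\tag{1}$$
For a mixing pair, Lemma 5 gives, almost surely,
$$\Lambda(z)\cap\Lambda(z')=0.\tag{2}$$

The vectors, finite-dimensional spaces and polynomials below are named by finite expressions in values of members of $\mathcal F$. There are countably many names, and each linear relation between named vectors is a countable union of internal events. This makes all the events we use measurable.

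### Recurrence

By the ergodic theorem, an event that occurs at time $0$ almost surely recurs at a set of times of positive density.

We also use this for *lists*. Suppose each line or plane determines a list of objects of bounded size, and shifting the line or plane shifts the list. Counting measure on the lists gives a finite measure-preserving extension of the original system. So, almost surely, a property enjoyed by a listed object at one time is enjoyed by that object at a set of times of positive density. In particular, a property that fails at only finitely many times never fails. We call all of this *recurrence*.

## 5. Polynomials on infinite progressions

Write $v_n=\phi(yg^n)$. Let $Q$ be the set of $(y,g,\mathbf n)\in G^2\times\mathbb Z_N^{d+1}$ satisfying the relation in Theorem 3. Since $\mathbb Z\subseteq V_0$, this relation holds in $V$. Let $E$ be the set of $(y,g)$ whose section in $Q$ has positive measure. Then $E$ has positive measure.

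**Lemma 7.** *Let $E'\subseteq E\times G$ have positive measure. Call $n$ marked if $S^n(y,g,h)\in E'$.*

*(a) There are $D,c>0$ such that for all large $M$, with probability at least $c$, some space of dimension at most $D$ contains $v_n$ for at least $cM$ marked $n\in[M]$.*

*(b) For every $L$, with positive probability there is an $L$-term progression of marked integers on which $v_n$ is a polynomial in $n$ of degree at most $d$.*

*Proof.* The set
$$Q'=\{(y,g,h,\mathbf n):(y,g,h)\in E',\ (y,g,\mathbf n)\in Q\}$$
has positive measure, say $2\eta$. Write $|\mathbf a|=\sum a_i$ and put
$$B=\{\mathbf a\in[M]^{d+1}:(S^{|\mathbf a|}(y,g,h),\mathbf n-\mathbf a)\in Q'\}.$$
With probability at least $\eta$, the set $B$ has density at least $\eta$.

For $\mathbf a\in B$, the integer $|\mathbf a|$ is marked. The cube relation expresses $v_{|\mathbf a|}$ as a sum of functions of $\mathbf a$, each independent of some coordinate. So the alternating sum of $v_{|\mathbf a|}$ vanishes on every axis-parallel box with all vertices in $B$.

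For (b), apply (Sz) to $B$. The unit boxes of the resulting grid show that the $(d+1)$-th differences of $v$ vanish along a long progression of marked integers.

For (a), Cauchy–Schwarz gives $\gg M^{2d+2}$ boxes in $B$. They give $\gg M^{d+2}$ cubes of marked integers in $[(d+1)M]$ with vanishing alternating sum. Embed the span of the values $\mathbb Q$-linearly in $\mathbb R$. Apply (M) with a prime between $(d+1)M$ and $2(d+1)M$, and rescale $M$. ∎

**Lemma 8.** *There is a space $A(y,g)\subseteq\Lambda(y\langle g\rangle)$ of almost surely bounded dimension, with $A(yg,g)=A(y,g)$, such that*
$$E_1=\{(y,g)\in E:\phi(y)\in A(y,g)\}$$
*has positive measure.*

*Proof.* Mark integers using $E\times G$. Let $a_D(M)$ be the expected maximum, over spaces of dimension at most $D$, of the number of marked $n\in[M]$ with $v_n$ in the space. By Lemma 7(a) there is a least $D$ with $\alpha=\limsup a_D(M)/M>0$. We have $D\ge1$, since $v_n\ne0$ almost surely. Choose $K$ with $a_{D-1}(K)\le\alpha K/2$.

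Split $[M]$ into blocks of length $K$, and consider the marked values lying in a maximising space. Blocks in which these values have rank less than $D$ contribute at most $\alpha M/2+O(K)$ in expectation. So for infinitely many $M$, the expected number of blocks in which they span the maximising space is $\gg M$.

For $0\in I\subseteq\{0,\dots,K-1\}$, let $U_n^I=\operatorname{span}\{v_{n+i}:i\in I\}$. Apply pigeonhole and Cauchy–Schwarz. For some $I$ and infinitely many $M$, the expected number of pairs $n\le n'$ in $[M]$ with $n$ marked and $U_n^I=U_{n'}^I$ is $\gg M^2$. By stationarity and the reverse Fatou lemma, there is $\beta>0$ such that, with positive probability, $0$ is marked and $\{n:U_n^I=U_0^I\}$ has upper density greater than $\beta$.

Let $A$ be the sum of all spaces occurring in the sequence $(U_n^I)$ with upper density greater than $\beta$. Almost surely there are at most $1/\beta$ of them. To see this, give the distinct spaces independent uniform labels in $[0,1]$. The label sequence is stationary, so its empirical measures converge weakly almost surely. Each space in question gives an atom of the limit of mass at least $\beta$.

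The space $A$ is shift-invariant, and $\phi(y)\in U_0^I\subseteq A$ on the event above. ∎

**Lemma 9.** *There is an $S$- and $T$-invariant space $U(y,g,h)\subseteq\Lambda(\text{plane})$ of bounded dimension such that, with positive probability, $(y,g)\in E_1$ and $\phi(y)\in U$.*

*Proof.* Let $B_i$ be the space that Lemma 8 assigns to column $i$. By Cauchy–Schwarz, both $(y,g)$ and $(y,h)$ lie in $E_1$ with positive probability. On this event $\phi(y)$ lies in the $S$-invariant space $A'=A(y,g)\cap\sum_iB_i$.

Put $W_i=\sum_{|i'-i|\le K}B_{i'}$. For some fixed $K$, we have $A'\subseteq W_0$ on a positive-measure part of the event. By recurrence there is $\beta>0$ such that, on a smaller positive-measure part, $A'\subseteq W_i$ for a set of $i$ of density at least $\beta$.

Let $U$ be the span of the vectors lying in $W_i$ for a set of $i$ of lower density at least $\beta$. It is invariant under both shifts. If $l$ such vectors are independent, averaging over $i$ gives $l\beta\le\sup_i\dim W_i$. So $\dim U$ is bounded. ∎

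**Proposition 10.** *For some $b\ge1$, with positive probability there is a nonzero polynomial $p$ of degree at most $d$, with coefficients in $A(y,g)$, such that $p(n)\in\Lambda(yg^{bn})$ for all $n\in\mathbb Z$.*

*Proof.* Let $C_j=U\cap\Lambda(\text{row }j)$. For finite $I\subseteq\mathbb Z$, define
$$\mathcal P_j(I)=\{p\in C_j[n]_{\le d}:p(i)\in\Lambda(y_{ij})\text{ for all }i\in I\},\qquad\pi_j(I)=\dim\mathcal P_j(I).$$
Call the function $\pi_j$ the *pattern* of row $j$.

*Step 1: patterns repeat.* By (1), $\mathcal P_j(I)=C_j[n]_{\le d}\cap Y_I$, where
$$Y_I=\{p\in U[n]_{\le d}:p(i)\in\Lambda(\text{column }i)\text{ for all }i\in I\}$$
does not depend on $j$. For each $l$, the condition $\dim(C[n]_{\le d}\cap Y_I)\ge l$ on a subspace $C$ is Zariski closed in each Grassmannian of $U$. Also $\pi_j(\emptyset)$ determines $\dim C_j$.

Grassmannians are Noetherian. So for each $j$ there is a finite family $\mathcal I\ni\emptyset$ such that every row $j'$ with $\pi_{j'}|_{\mathcal I}=\pi_j|_{\mathcal I}$ satisfies $\pi_{j'}\ge\pi_j$ everywhere. Call $(\mathcal I,\pi_j|_{\mathcal I})$ a *certificate* for row $j$. Rows with a common certificate have equal patterns. There are only countably many possible certificates. By recurrence, almost surely $\pi_j=\pi_0$ for some $j\ge1$.

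*Step 2: patterns are periodic.* Fix a typical $g$. Each name $a$ for a finite-dimensional subspace of $\Lambda(y\langle g\rangle)$ defines a pattern $\pi^a(y)$ by the formula above. This is a measurable function of $y$ with values in a standard Borel space. By Step 1, almost surely
$$\pi_0=\pi^a(y)=\pi^{a'}(yh^j)$$
for some $a,a'$ and some $j\ge1$. By Lemma 5, $\pi_0$ almost surely lies in a countable set depending only on $g$.

Apply recurrence for $S$, with $g$ still fixed. Almost surely there is $r\ge1$ with $\pi_0\circ S^r=\pi_0$. That is, $\pi_0(I+r)=\pi_0(I)$ for all $I$.

*Step 3: extension.* Choose $r$ such that the event
$$E'=\{(y,g)\in E_1,\ 0\ne\phi(y)\in U,\ \pi_0\text{ has period }r\}$$
has positive measure. Apply Lemma 7(b) and pass to a subprogression. With positive probability we obtain a nonzero polynomial $p$ with coefficients in $A(y,g)\cap U$ and $p\in\mathcal P_0(I_L)$. Here
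$$I_l=\{a,a+b,\dots,a+(l-1)b\},\qquad r\mid b,\qquad L>(d+1)\dim U+1.$$

The dimensions $\pi_0(I_l)$ are nonincreasing in $l$, so $\pi_0(I_l)=\pi_0(I_{l+1})$ for some $1\le l<L$. For each $m\in\mathbb Z$, the space $\mathcal P_0(I_{l+1}+mb)$ lies in both $\mathcal P_0(I_l+mb)$ and $\mathcal P_0(I_l+(m+1)b)$. By periodicity all three have the same dimension, so they coincide.

Hence $p(i)\in\Lambda(yg^i)$ for all $i\in a+b\mathbb Z$. Fix values of $a,b$ occurring with positive probability, shift by $a$, and rescale the variable. ∎

## 6. Gluing the polynomials

Fix $b$ from Proposition 10. Call a nonzero vector-valued polynomial *primitive* if its coordinates have no nonconstant common factor. Write $p\parallel q$ if all $2\times2$ minors of the pair vanish. We use three standard facts:

- parallel primitive polynomials are scalar multiples of each other;
- a primitive polynomial in one variable has no complex zero;
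- a primitive polynomial in two variables has finitely many complex zeros.

The polynomials described in Proposition 10, together with zero, form a vector space. Fix a value $\rho\ge1$ of its rank over $\mathbb Q(n)$ that occurs with positive probability. Put
$$V'=\textstyle\bigwedge^\rho V,\qquad\Lambda'(X)=\bigwedge^\rho\Lambda(X),\qquad D=d\rho.$$
Exterior powers commute with intersections of subspaces, so (1) and (2) hold for $\Lambda'$.

A *curve* on the line $(y,g)$ is a primitive $p\in V'[n]$ of degree at most $D$ such that:

1. $p(n)\in\Lambda'(yg^{bn})$ for all $n\in\mathbb Z$;
2. for some $\psi\in\bigwedge^\rho\mathcal F$ and rational $\beta>0$, we have $\psi(yg^{bn})\in\mathbb Q^\times p(n)$ on a set of lower density at least $\beta$.

Nonproportional curves are parallel at only finitely many integers. So for fixed $\psi,\beta$, the curves up to scalars form a list of size at most $1/\beta$. Conversely, recurrence shows that a primitive polynomial which satisfies condition 1 and belongs to any shift-equivariant bounded list almost surely satisfies condition 2.

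*Curves exist with positive probability.* When the rank is $\rho$, take $\rho$ polynomials from Proposition 10 that are independent over $\mathbb Q(n)$, and take the primitive part of their wedge product. Up to a scalar it does not depend on the choice, so it forms a list of size one. It satisfies the inclusion in condition 1 for all but finitely many $n$, and hence for all $n$ by recurrence.

*Almost surely, a curve is determined by any one of its values.* If two curves agree at one integer, recurrence makes them parallel infinitely often. So they are proportional, and hence equal.

The definition of a curve and this uniqueness statement apply also to any countable enlargement of $\mathcal F$, with $V_0$ unchanged, and to any admissible law.

**Lemma 11.** *Suppose $\mathcal F$ is closed for an admissible law. Almost surely the following holds. If $p,q$ are curves on $(y,g),(y,h)$ with $p(0)=q(0)$, then there is $P\in V'[i,j]$, of degree at most $D$ in each variable, with $P(\cdot,0)=p$ and $P(0,\cdot)=q$. Every row and column of $P$ is a curve on the corresponding line of the array $yh^{bj}g^{bi}$.*

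*Proof.* We index rows and columns by this array and use recurrence for $S^b$ and $T^b$. Fix the parameters of a list containing $p$ and use them on all rows. Do the same for $q$ and the columns. There are countably many choices.

By recurrence along row $0$, there are a set $I\ni0$ of $2D+1$ integers and listed curves $q_i$ on the columns $i\in I$, with $q_0=q$ and $p(i)\parallel q_i(0)$. Now apply recurrence in the other direction to the tuple $(q_i)_{i\in I}$. For every $j$ in a set $J$ of positive density, row $j$ has a listed curve $p_j$ with
$$p_j(i)\parallel q_i(j)\qquad(i\in I).$$

Regard these conditions as a homogeneous linear system for a polynomial of degree at most $D$, with coefficients in the span of the coefficients of the $q_i$. The system depends polynomially on $j$ and has a nonzero solution for infinitely many $j$. So it has a nonzero solution $\tilde P(i,j)$ that is polynomial in $j$.

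For $j\in J$, the minors of $\tilde P(\cdot,j)$ and $p_j$ have degree at most $2D$ and vanish on $I$. Thus they vanish identically. The primitive part $P$ of $\tilde P$ therefore satisfies $P(\cdot,j)\parallel p_j$ for all but finitely many $j\in J$.

For $\beta'>0$, consider the primitive polynomials in two variables that are parallel to a listed curve on a set of rows of lower density at least $\beta'$. Two nonproportional ones can be parallel on only finitely many rows. So, up to scalars, they form a bounded list, equivariant under both shifts. We may therefore apply recurrence to $P$.

All but finitely many rows and columns of $P$ are primitive, so all are. For $i\in I$, we have $P(i,j)\parallel q_i(j)$ infinitely often, so $P(i,\cdot)$ is a multiple of $q_i$. Then $P(i,0)\parallel p(i)$ on $I$, so $P(\cdot,0)$ is a multiple of $p$. Rescale so that $P(\cdot,0)=p$ and $P(0,\cdot)=q$.

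Column $0$ has degree at most $D$. By recurrence so do infinitely many columns, whence $\deg_jP\le D$.

Row $0$ satisfies condition 1, so infinitely many rows do. Interpolation in $j$ gives $P(i,j)\in\Lambda'(\text{column }i)$ for all $i,j$. Symmetrically, $P(i,j)\in\Lambda'(\text{row }j)$. By (1), every row and column satisfies condition 1. Condition 2 follows by recurrence. ∎

Consider pairs $\gamma=(y,v)$ with $0\ne v\in\Lambda'(y)$, and write $\operatorname{val}\gamma=v$. Let $R(\gamma)$ be the set of $g$ for which $(y,g)$ carries a curve $p$ with $p(0)=v$. For such $g$ define
$$\tau_g^n\gamma=(yg^{bn},p(n)).$$
On the null set where $p$ is not unique, choose the one with the first name.

Lemma 11 and uniqueness give the following for almost every $(y,g,h)\in G^3$. For every $\gamma$ over $y$ with $g,h\in R(\gamma)$, and all integers $i,j$, both sides of
$$\tau_g^i\tau_h^j\gamma=\tau^j_{h^{g^{bi}}}\tau_g^i\gamma\tag{3}$$
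are defined, and they are equal.

We also need a statement for conjugate directions.

**(C)** *For almost every $(y,g,u)\in G^3$, put $g'=g^{u^b}$. For every $\gamma$ over $y$ with $g,g'\in R(\gamma)$, the function $\operatorname{val}(\tau_g^i\tau_{g'}^j\gamma)$ agrees, wherever it is defined, with a polynomial of degree at most $D$ in each variable.*

To prove (C), write $g=c^x$. By Fubini it suffices to treat each fixed $c$. The pair $(g,g')$ then has an admissible law. Use Lemma 6 to enlarge $\mathcal F$ to a space closed for this law, and apply Lemma 11 to that space. The original curves remain curves for the enlarged space. Uniqueness there identifies them with the corresponding rows and columns of $P$.

**Proposition 12.** *There are a set $R\subseteq G$ of positive measure and a function $\Psi:G\to V'$, invariant under $Z$, such that:*

*(a) $R$ is invariant under every conjugation, up to null sets;*

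*(b) for almost every $(x,g)\in G\times R$, the map $n\mapsto\Psi(xg^{bn})$ is a polynomial of degree at most $2D$;*

*(c) $\Psi(x)\ne\Psi(x')$ for almost every $(x,x')$.*

*Proof.* Every application of (3) or (C) below is at a uniformly distributed triple.

Take a typical $(y,g,h)$ and any $\gamma$ over $y$ with $g,h\in R(\gamma)$. By (3), $h^{g^b}\in R(\tau_g\gamma)$. Apply (3) at $\tau_g\gamma$, with directions $h^{g^b}$ and $g$ and with $j=-1$. This gives $h^{g^b}\in R(\gamma)$.

So, for almost every $y$ and every $\gamma$ over $y$, conjugation by $g^b$ preserves $R(\gamma)$ up to null sets for almost every $g\in R(\gamma)$. If $\mu(R(\gamma))>0$, then (G) shows that every conjugation does so.

Next, (3) shows that
$$H(m,n)=\operatorname{val}(\tau_g^m\tau_h\tau_g^n\gamma)$$
is defined for all integers $m,n$. With the two directions exchanged, (3) also gives
$$H(m,n)=\operatorname{val}(\tau_g^m\tau_{g'}^n\tau_h\gamma),\qquad g'=g^{h^b}.$$
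By (C) at $(yh^b,g,h)$, the function $H$ is a polynomial of degree at most $D$ in each variable. Applying (3) at $\tau_g^{-n}\gamma$ gives
$$\operatorname{val}(\tau_{h^{g^{bn}}}\gamma)=H(n,-n).\tag{4}$$

Curves exist with positive probability. So there is $\psi\in\bigwedge^\rho\mathcal F$ such that $\gamma=(y,\psi(y))$ has $\mu(R(\gamma))>0$ for a positive-measure set of $y$. Choose a typical such $y$ and a typical $h\in R:=R(\gamma)$. Then (a) holds, and $h^x\in R$ for almost every $x$. Define
$$\Psi(x)=\operatorname{val}(\tau_{h^x}\gamma),$$
with $\Psi(x)=0$ when $h^x\notin R$. Equation (4), with $h^x$ in place of $h$, gives (b) by Fubini.

Finally, $0\ne\Psi(x)\in\Lambda'(y(h^b)^x)$ almost everywhere. For uniform $y,h,x,x'$, the pair $\big(y(h^b)^x,\,y(h^b)^{x'}\big)$ has the law of $(z,z[g^b,u])$, so it is mixing. By (2) and Fubini, (c) holds for a typical choice of $y,h$. ∎

Linear relations between values of $\Psi$ are measurable, by the convention in Section 4.

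## 7. Proof of Theorem 3

Let $\mathcal J$ be the set of finite sums $\sum_ac_a\,a$ in the group algebra $\mathbb Q[G]$ such that
$$\sum_ac_a\Psi(x_1ax_2)=0\quad\text{for almost every }(x_1,x_2).$$
Translation invariance makes $\mathcal J$ a two-sided ideal. We work in $\mathcal A=\mathbb Q[G]/\mathcal J$, where every element of $Z$ equals $1$. Put $m=2D+1$ and
$$Y=\{g\in G:(g^b-1)^m=0\text{ in }\mathcal A\}.$$
This set is measurable by Fubini, and is invariant under $Z$. Since $x_1g^{bn}x_2=x_1x_2(g^{x_2})^{bn}$, Proposition 12(a) and (b) show that $Y$ contains almost all of $R$.

If $t\in\mathcal A$ is unipotent, then $t^n$ is a polynomial in $n\in\mathbb Z$ with coefficients in $\mathcal A$. We use this three times.

*The set $Y$ has full measure.* Let $g\in Y$ and $t=g^b$. By recurrence, for almost every $u\in Y$ the polynomial
$$n\mapsto\big((ut^n)^b-1\big)^m$$
has infinitely many zeros. So it vanishes identically, and $ut\in Y$. Thus right translation by $t$ preserves $Y$ up to null sets. By (G), every right translation does so. Fubini gives $\mu(Y)=\mu(Y)^2$, so $\mu(Y)=1$.

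*The set $Y$ is all of $G$.* Fix $a\in G$. By (LS), for almost every $(g,h)$ we have $g,h\in Y$ and $ag^{bi}h^{bj}\in Y$ for all $i,j\ge1$. So the polynomial
$$(i,j)\mapsto\big((ag^{bi}h^{bj})^b-1\big)^m$$
vanishes identically. Setting $i=j=0$ gives $a\in Y$.

*Every element of $G$ is unipotent in $\mathcal A$.* By (G), any $a\in G$ equals in $\mathcal A$ a product $t_1\cdots t_l$ of $b$-th powers. These are unipotent, so $a(n)=t_1^n\cdots t_l^n$ lies in $\mathcal A[n]$. As $Y=G$,
$$(a(n)-1)^m\big(1+a(n)+\dots+a(n)^{b-1}\big)^m=0.$$
The second factor has constant term $b^m$, so it is invertible in $\mathcal A[[n]]$. Hence $(a(n)-1)^m=0$, and in particular $(a-1)^m=0$.

If $a^2\in Z$, then $0=(a-1)^m=(-2)^{m-1}(a-1)$, so $a=1$ in $\mathcal A$. By (I), such elements generate $G$. Therefore $a-1\in\mathcal J$ for every $a\in G$.

By Fubini, $\Psi(x)=\Psi(x')$ for almost every $(x,x')$. This contradicts Proposition 12(c). Theorem 3 follows, and with it Theorems 1 and 2. ∎
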